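\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}[section]
\newtheorem{Def}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\asdim}{\operatorname{asdim}}

\begin{document}

\title{Manifolds with sub-Euclidean balls lose a dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gromov conjectured that a complete Riemannian $n$-manifold whose balls of some radius $R$ are uniformly smaller than Euclidean ones looks at most $(n-1)$-dimensional on a large scale. We prove this for the inductive notion of dimension, with the sharp volume threshold, at a scale linear in $R$, and with no further assumption on the manifold. We deduce that a complete, uniformly 1-acyclic 3-manifold is quasi-isometric to a tree unless the supremum of the volumes of its $R$-balls is at least $4\pi R^3/3$ for every $R$. We also obtain the conjectured finiteness of the Urysohn width for $n$-manifolds of asymptotic dimension at most $n$.
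\end{abstract}

{\bf Keywords:} uniform volume growth, quasi-tree, inductive dimension, Urysohn width, macroscopic scalar curvature.

\medskip
{\bf MSC 2020 Classification:} 53C23, 51F30, 54F45, 49Q22.

\section{Introduction}

Benjamini \& Georgakopoulos \cite{BG} proved that a complete planar surface is either quasi-isometric to a tree or contains, for every $R$, a ball of radius $R$ and area more than $R^2/8$. They asked what takes the place of this dichotomy in three dimensions. Their result is an instance of the principle that a uniform shortage of volume forces a loss of dimension, and Gromov \cite{GrLarge} predicted the exact threshold for this principle. For a complete Riemannian $n$-manifold $M$ write
\[
V(R):=\sup_{x\in M}\vol B_x(R),
\]
and let $\omega_n$ be the volume of the Euclidean unit ball. The prediction is that if $V(R)<\omega_nR^n$ for a single radius $R$, then $M$ is less than $n$-dimensional on a large scale. It is usually stated in terms of the filling radius \cite{Gu11} or the Urysohn width \cite{KZ}.

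Our main result confirms the prediction when dimension is measured inductively, by means of separators. For $D>0$ and a compact metric space $K$, we write $\Ind_DK\le-1$ if $K$ is empty. For $k\geq 0$ we write $\Ind_DK\le k$ if any two compact subsets of $K$ at distance at least $D$ are separated in $K$ by a compact set $L$ with $\Ind_DL\le k-1$. Subsets always carry the restricted metric.

\begin{theorem}\label{thm main}
For every $n\ge2$ there is a constant $C_n$ with the following property. Let $M$ be a complete Riemannian $n$-manifold, and suppose $V(R)\le\theta\omega_nR^n$ for some $R>0$ and $\theta\in(0,1)$. Then every compact $K\subseteq M$ satisfies
\[
\Ind_DK\le n-1,\qquad\text{where } D=C_n(1-\theta)^{-2}R.
\]
\end{theorem}

Euclidean space shows that $\theta=1$ cannot be allowed. We assume no curvature bound, no group action, and nothing about the volumes at radii other than $R$.

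From this we obtain a three-dimensional version of the dichotomy of \cite{BG}, with the best possible constant. Call $M$ \emph{uniformly 1-acyclic} if there is a function $\beta$ such that every loop in a ball $B_x(r)$ is null-homologous over $\Z_2$ in $B_x(\beta(r))$.

\begin{theorem}\label{thm tree}
Let $M$ be a complete, uniformly 1-acyclic, Riemannian 3-manifold. If $V(R)<\frac43\pi R^3$ for some $R>0$, then $M$ is quasi-isometric to a tree.
\end{theorem}

A hypothesis on short loops is needed, as the product of $\R^2$ with a circle shows. Our next result concerns the Urysohn width in all dimensions.

\begin{theorem}\label{thm width}
Let $M$ be a complete Riemannian $n$-manifold, $n\geq 2$, of asymptotic dimension at most $n$. If $V(R)<\omega_nR^n$ for some $R>0$, then $M$ has finite Urysohn $(n-1)$-width.
\end{theorem}

By a theorem of Papasoglu \cite{PaGrowth}, the bound on the asymptotic dimension holds whenever $M$ has bounded geometry and uniform volume growth $O(r^\alpha)$ for some $\alpha<n+1$.

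The form of Gromov's conjecture recorded in \cite{Gu11} says that infinite filling radius implies $V(R)\ge\omega_nR^n$ for all $R$. Its basic case is that of uniformly contractible manifolds, and in dimension three we settle that case.

\begin{corollary}\label{cor contr}
Let $M$ be a complete, uniformly contractible, Riemannian $n$-manifold, $n\geq 2$. If $n=3$, or if $\asdim M\le n$, then $V(R)\ge\omega_nR^n$ for every $R>0$.
\end{corollary}

We do not prove the filling radius or Urysohn width form of the conjecture for all manifolds; the remaining obstacle is described in Section~\ref{sec questions}.

\medskip
With a small constant in place of $\omega_n$, those two forms were proved by Guth \cite{Gu11,Gu17}. Papasoglu \cite{PaWidth} found a proof by induction on separating sets, and Nabutovsky \cite{Nab} improved the threshold to $(R/c_n)^n$ with $c_n$ linear in $n$; the Euclidean value has $c_n$ of order $\sqrt n$. The closest predecessor of Theorem~\ref{thm tree} is due to Alpert, Balitskiy \& Guth \cite{ABG}. They bound the Urysohn 1-width of a complete orientable 3-manifold in terms of its first Betti number, if loops in unit balls bound in the concentric balls of radius 2 and $V(10)\le4$. (In $\R^3$ we have $V(10)\approx4189$.) A loss of two dimensions, as in their theorem, cannot be expected for $n\ge4$ \cite{KS}.

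At the sharp threshold, Kong \& Zhu \cite{KZ} obtain volume growth $O(r^{n-1})$ assuming non-negative Ricci curvature, and Chodosh \& Vikman \cite{CV} prove $V(R)\ge\pi R^2$ for the universal cover of any Riemannian 2-torus. For comparison, Theorem~\ref{thm main} gives $V(R)\ge\omega_nR^n$ for every metric on $\R^n$ that is bi-Lipschitz to the Euclidean one, periodic or not (see the remark after Lemma~\ref{lem zero}). Under the infinitesimal hypothesis of uniformly positive scalar curvature, a width bound in all dimensions has recently been announced \cite{OAI}.

\medskip
Our proof is a descent in the spirit of Schoen \& Yau \cite{SY} and of \cite{PaWidth}, but it uses no minimal hypersurfaces. The property that descends is the existence of a finite family of functions that jointly violate the Euclidean isoperimetric inequality at every point. We call such a family a \emph{certificate}. In Section~\ref{sec descent} we show that a certificate passes to a suitable separator with arbitrarily small loss. In Section~\ref{sec balls} we produce a certificate from the volume bound at one radius.

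\section{Preliminaries}

\subsection{Basic definitions}

Manifolds are smooth, connected and without boundary, $d$ is the Riemannian distance, and balls are open. A compact set $L\subseteq K$ \emph{separates} $X$ from $Y$ in $K$ if $K\setminus L$ is the disjoint union of two relatively open sets, one containing $X$ and the other containing $Y$. We write $t_+:=\max(t,0)$ and $\omega_0:=1$.

A space has \emph{finite Urysohn $k$-width} if it has a continuous map to a simplicial complex of dimension at most $k$ whose fibres have uniformly bounded diameters. It is \emph{uniformly contractible} if there is a function $\beta$ such that each ball $B_x(r)$ is contractible in $B_x(\beta(r))$. A complete, uniformly contractible $n$-manifold has infinite filling radius, and hence infinite Urysohn $(n-1)$-width \cite{GrFill,GrLarge}.

We use asymptotic dimension only through the following standard property \cite{BD}. If $\asdim M\le n$, then for every $\eps>0$ there is an $\eps$-Lipschitz map from $M$ to a complex of dimension at most $n$, made of standard regular simplices, under which the preimages of simplices have uniformly bounded diameters. As $M$ is proper, the complex can be taken locally finite.

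All our applications of Theorem~\ref{thm main} go through the next lemma.

\begin{lemma}\label{lem zero}
Suppose $\Ind_DK\le k$ and $j\le k+1$. For $1\le i\le j$ let $X_i,Y_i\subseteq K$ be compact sets at distance at least $D$. Then there is a continuous $F:K\to\R^j$ with $F_i=-1$ on $X_i$ and $F_i=1$ on $Y_i$, such that $\Ind_DF^{-1}(0)\le k-j$.
\end{lemma}
\begin{proof}
Put $L_0:=K$, and choose $L_i$ separating $X_i\cap L_{i-1}$ from $Y_i\cap L_{i-1}$ in $L_{i-1}$, with $\Ind_DL_i\le k-i$. Take a continuous function $L_{i-1}\to[0,1]$ that vanishes exactly on $L_i$ and equals 1 on $(X_i\cup Y_i)\cap L_{i-1}$, and change its sign on the side of $L_i$ containing $X_i\cap L_{i-1}$. Extend it by $-1$ on $X_i$ and $1$ on $Y_i$, and then to a function $F_i$ on $K$ by Tietze's theorem. Then $F^{-1}(0)=L_j$.
\end{proof}

{\bf Remark:} If $K$ is a topological $n$-cube whose opposite faces are at distance at least $D$, then $\Ind_DK\le n-1$ fails. Indeed, by the Poincar\'e--Miranda theorem every continuous $F:K\to\R^n$ with $F_i=\mp1$ on the $i$th pair of faces has a zero.

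\subsection{Rectifiable sets}\label{sec rect}

Let $\cH^k$ denote Hausdorff measure, normalised to agree with Lebesgue measure on $\R^k$. A \emph{$k$-set} is a compact set $S\subseteq M$ with $\cH^k(S)<\infty$ that is covered, up to an $\cH^k$-null set, by countably many $k$-dimensional $C^1$ submanifolds. Thus every compact subset of $M$ is an $n$-set, and the 0-sets are the finite sets.

A Lipschitz function $f:M\to\R$ is differentiable along the covering submanifolds at almost every point of $S$. This defines its tangential gradient $\nabla^Sf$ almost everywhere on $S$. If $u:M\to\R$ is Lipschitz and $k\ge1$, then $L_s:=S\cap u^{-1}(s)$ is a $(k-1)$-set for almost every $s$, and the coarea formula
\[
\int_S g\,|\nabla^Su|\,d\cH^k=\int_\R\int_{L_s}g\,d\cH^{k-1}\,ds
\]
holds for all Borel $g\ge0$ \cite[3.2.22]{Fed}. In particular any given $\cH^k$-null subset of $S$, and also the set $\{\nabla^Su=0\}$, meets almost every $L_s$ in an $\cH^{k-1}$-null set. For almost every $s$, the tangent plane of $L_s$ at almost each of its points is the orthogonal complement of $\nabla^Su$ in the tangent plane of $S$.

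\subsection{Manning's theorem}

As in \cite{BG}, we recognise quasi-trees by their bottlenecks.

\begin{theorem}[\cite{Man}]\label{thm Manning}
A geodesic space is quasi-isometric to a tree if and only if there is $\delta>0$ such that any two points $x,y$ have a midpoint $m$ for which every $x$--$y$ path meets $B_m(\delta)$.
\end{theorem}

\section{Certificates and separators}\label{sec descent}

\begin{Def}
Let $S$ be a $k$-set and let $\theta,\eta>0$. A \emph{$(\theta,\eta)$-certificate} on $S$ is a finite family of triples $(f_i,a_i,A_i)$, where $f_i\ge0$ is a bounded Lipschitz function on $M$, $a_i\ge0$ is a Borel function on $S$, and $A_i>0$ is a number, such that
\begin{enumerate}[{\rm(C1)}]
\item $\sum_if_i>0$ everywhere on $S$;
\item $\int_Sa_i^{k+1}\,d\cH^k\le\theta\,(k+1)^{k+1}\omega_kA_i$ for every $i$;
\item $\sum_i|\nabla^Sf_i|\le\sum_if_i\,(a_i-A_i-\eta)$ holds $\cH^k$-almost everywhere on $S$.
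\end{enumerate}
\end{Def}

To understand the constant in (C2), think of $f_i$ as the indicator of a ball of radius $r$ in $\R^k$. If $a_i=(k+1)/r$ on this ball and zero outside, and $A_i=1/r$, then (C2) is an equality for $\theta=1$, while $a_i-A_i=k/r$ is the ratio of perimeter to volume.

For $k=0$ and $\theta<1$, (C2) gives $a_i<A_i$ everywhere, which is incompatible with (C1) and (C3) at any point. Thus
\begin{equation}\label{empty}
\text{a 0-set carrying a $(\theta,\eta)$-certificate with $\theta<1$ is empty.}
\end{equation}

The separator in the following lemma is a level set of a function $u$ defined by a fixed point problem. Each triple transports its mass, ordered by $u$, onto parallel slices of the unit ball. This is the first step of Knothe's map \cite{Kno}, as used in Gromov's proof of the isoperimetric inequality \cite{MS}. In turn $u$ is recovered from these transports as a barycentre, a device borrowed from \cite{BCG}. To keep the separator away from two given sets we tilt the measure on the ball by a parameter $h$, which plays the role of the prescribed mean curvature of a $\mu$-bubble \cite{GrFour}.

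\begin{lemma}\label{lem descent}
For every $k\ge1$ there is $\Lambda=\Lambda(k)\geq 4$ such that the following holds. Let $0<\theta<\theta'<1$ and $\eta>0$, and put
\[
\eps:=\min\Big\{\frac{\eta}{10},\ \frac{1-\theta/\theta'}{10\Lambda}\Big\}.
\]
Let $S$ be a $k$-set carrying a $(\theta,\eta)$-certificate. Then any two compact sets $X,Y\subseteq S$ at distance at least $\pi/\eps^2$ are separated in $S$ by a $(k-1)$-set carrying a $(\theta',\eta/2)$-certificate.
\end{lemma}

\begin{proof}
We may assume that $X$ and $Y$ are non-empty. Put $\lambda:=\theta/\theta'$, and let
\[
d\nu(z):=\frac{\omega_{k-1}}{\omega_k}\,(1-z^2)^{(k-1)/2}\,dz
\]
be the law of the first coordinate of a uniform point in the unit ball of $\R^k$. Set $\Lambda:=4/\nu([\frac12,\frac34])$, so that $\eps\leq 1/40$. Choose $b\in[\frac34,1)$ with $\nu([-b,b])\ge(1+\lambda)/2$.

\medskip
\emph{Step 1: subdividing the certificate.}
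Let $(f_i,a_i,A_i)$ be the given certificate. For $j\in\Z$ put $h_j:=\sinh(\eps j)$ and $w_j:=\cosh(\eps j)$, and choose $J$ with $h_J\ge\Lambda\max_iA_i$. The solution of $\sigma'=\eps\cosh(\eps\sigma)$, $\sigma(0)=0$, is an increasing bijection $(-T,T)\to\R$, where $T=\pi/(2\eps^2)$. Extend it by $\pm\infty$ outside this interval, and let $\xi(x)$ be the truncation of $\sigma(d(x,X)-T)$ to $[-J,J]$. Then $\xi$ is Lipschitz, equals $-J$ on $X$ and $J$ on $Y$, and $|\nabla^S\xi|\le\eps\cosh(\eps\xi)$ almost everywhere.

The functions $\chi_j:=(1-|\xi-j|)_+$, for $|j|\le J$, satisfy $\sum\chi_j=1$ and $\sum j\chi_j=\xi$. By the convexity of $\cosh$,
\[
\sum_j|\nabla^S\chi_j|\le2|\nabla^S\xi|\le2\eps\sum_j\chi_jw_j
\]
almost everywhere. Let $h:=\sum_j\chi_jh_j$. Since $|h_{j\pm1}-h_j|\le2\eps w_j$, we have
\begin{equation}\label{h close}
|h_j-h(x)|\le2\eps w_j\quad\text{whenever }\chi_j(x)>0.
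\end{equation}
For $\alpha=(i,j)$ put $f_\alpha:=f_i\chi_j$, and write $a_\alpha,A_\alpha,h_\alpha,w_\alpha$ for $a_i,A_i,h_j,w_j$. By (C3) and the product rule,
\begin{equation}\label{chopped}
\sum_\alpha|\nabla^Sf_\alpha|\le\sum_\alpha f_\alpha\,(a_\alpha-A_\alpha-\eta+2\eps w_\alpha)
\end{equation}
almost everywhere on $S$.

\medskip
\emph{Step 2: the target measures.}
Define the affine function
\[
p_\alpha(z):=A_\alpha+h_\alpha z-5\eps|h_\alpha|.
\]
We choose a compact interval $I_\alpha\subseteq[-b,b]$ on which $p_\alpha>0$, and such that $\int_{I_\alpha}p_\alpha\,d\nu\ge\lambda A_\alpha$. If $h_\alpha\ge\Lambda A_\alpha$ we take $I_\alpha=[\frac12,\frac34]$; here $p_\alpha\ge h_\alpha/4$, so the integral is at least $A_\alpha$. If $h_\alpha\le-\Lambda A_\alpha$ we take $I_\alpha=[-\frac34,-\frac12]$. In the remaining case the symmetry of $\nu$ gives
\[
\int_{-b}^bp_\alpha\,d\nu>(1-5\eps\Lambda)A_\alpha\,\nu([-b,b])\ge\Big(\frac{1+\lambda}2\Big)^2A_\alpha\ge\lambda A_\alpha,
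\]
and we take a large enough compact subinterval of $\{p_\alpha>0\}\cap[-b,b]$.

Let $Q_\alpha:[0,1]\to I_\alpha$ be the inverse of the distribution function of the probability measure proportional to $p_\alpha\nu$ on $I_\alpha$. It is increasing and $C^1$, and
\begin{equation}\label{Q}
Q_\alpha'(t)\ge\frac{\lambda\,\omega_kA_\alpha}{\omega_{k-1}(1-z^2)^{(k-1)/2}\,p_\alpha(z)},\qquad\text{where }z=Q_\alpha(t).
\end{equation}

\medskip
\emph{Step 3: the fixed point.}
Put $N_\alpha:=\theta(k+1)^{k+1}\omega_kA_\alpha$ and $\tau:=\eps\min_S\sum_\alpha f_\alpha$, which is positive by (C1). For continuous $v:S\to[0,1]$ and $s\in[0,1]$ define
\[
G^v_\alpha(s):=\frac1{N_\alpha}\int_{\{v\le s\}}a_\alpha^{k+1}\,d\cH^k,\qquad Z^v_\alpha:=Q_\alpha\circ G^v_\alpha.
\]
By (C2), $G_\alpha^v$ takes values in $[0,1]$. So $Z_\alpha^v$ is a well-defined, non-decreasing, right-continuous function with values in $I_\alpha$. For each $x\in M$, let $\Phi v(x)$ be the unique minimiser on $[0,1]$ of
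\begin{equation}\label{objective}
s\longmapsto\sum_\alpha f_\alpha(x)\int_0^sZ_\alpha^v(t)\,dt+\frac\tau2s^2.
\end{equation}
This function is $\tau$-strongly convex and $|Z^v_\alpha|\le1$, so
\[
|\Phi v(x)-\Phi v(x')|\le\tau^{-1}\sum_\alpha|f_\alpha(x)-f_\alpha(x')|.
\]
Thus $\Phi v$ is $\ell$-Lipschitz for a constant $\ell$ independent of $v$. If $v_m\to v$ uniformly, then $G_\alpha^{v_m}\to G_\alpha^v$ at every point of continuity of the latter. The functions \eqref{objective} then converge uniformly in $(x,s)$, and by strong convexity $\Phi v_m\to\Phi v$ uniformly. Schauder's theorem, applied to the compact convex set of $\ell$-Lipschitz maps $S\to[0,1]$, yields a $v$ with $\Phi v|_S=v$. Put $u:=\Phi v$, a Lipschitz function on all of $M$, and drop the superscript $v$.

At a point of $X$, only indices with $j=-J$ contribute to \eqref{objective}, and these have $Z_\alpha\le-\frac12$. As $\tau<\frac12\sum f_\alpha$, the function \eqref{objective} is decreasing there. Hence $u=1$ on $X$, and similarly $u=0$ on $Y$. Consequently $L:=S\cap u^{-1}(s)$ separates $X$ from $Y$ for every $s\in(0,1)$.

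By Section~\ref{sec rect} we can fix $s\in(0,1)$ with the following properties. The set $L$ is a $(k-1)$-set. At $\cH^{k-1}$-almost every $x\in L$, inequality \eqref{chopped} holds, the functions $u$ and $f_\alpha$ are differentiable along a covering submanifold $\Gamma$ of $S$, we have $\nabla^Su\ne0$, and $e:=\nabla^Su/|\nabla^Su|$ is normal to $L$. Finally, each $G_\alpha$ is differentiable at $s$ and, by the coarea formula,
\begin{equation}\label{density}
\int_L\frac{a_\alpha^{k+1}}{|\nabla^Su|}\,d\cH^{k-1}\le N_\alpha G'_\alpha(s).
\end{equation}
Write $z_\alpha:=Z_\alpha(s)$, $z'_\alpha:=Z_\alpha'(s)\geq 0$ and $\rho_\alpha:=\sqrt{1-z_\alpha^2}\in(0,1]$.

\medskip
\emph{Step 4: the certificate on $L$.}
At each $x\in L$, the minimality of $s$ in \eqref{objective} gives
\begin{equation}\label{bary}
\sum_\alpha f_\alpha z_\alpha=-\tau s.
\end{equation}
We differentiate this relation at a typical $x\in L$. Let $c$ be a $C^1$ curve in $\Gamma$ with $c(0)=x$ and $c'(0)=e$, and put $s_t:=u(c(t))$. For small $t$, minimality at $c(t)$ says that
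\[
\sum_\alpha f_\alpha(c(t))Z_\alpha(s_t-)+\tau s_t\ \le\ 0\ \le\ \sum_\alpha f_\alpha(c(t))Z_\alpha(s_t)+\tau s_t.
\]
Both $Z_\alpha(s_t-)$ and $Z_\alpha(s_t)$ equal $z_\alpha+tz'_\alpha|\nabla^Su|+o(t)$. Therefore
\[
\Big(\tau+\sum_\alpha f_\alpha z'_\alpha\Big)|\nabla^Su|=-\sum_\alpha z_\alpha\,\partial_ef_\alpha.
\]
By Cauchy--Schwarz, $\rho_\alpha|\nabla^Lf_\alpha|-z_\alpha\partial_ef_\alpha\le|\nabla^Sf_\alpha|$. Summing over $\alpha$ and using \eqref{chopped}, we get
\begin{equation}\label{tangential}
\sum_\alpha\rho_\alpha|\nabla^Lf_\alpha|\le\sum_\alpha f_\alpha\big(a_\alpha-z'_\alpha|\nabla^Su|-A_\alpha-\eta+2\eps w_\alpha\big).
\end{equation}

The tilts nearly cancel. Indeed, \eqref{bary}, \eqref{h close} and the choice of $\tau$ give
\[
\sum_\alpha f_\alpha h_\alpha z_\alpha=-\tau sh+\sum_\alpha f_\alpha(h_\alpha-h)z_\alpha\le3\eps\sum_\alpha f_\alpha w_\alpha.
\]
So we may add $\sum f_\alpha(3\eps w_\alpha-h_\alpha z_\alpha)$ to the right-hand side of \eqref{tangential}. As $w_\alpha\le1+|h_\alpha|$ and $5\eps\le\eta/2$, the outcome is
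\begin{equation}\label{new C3}
\sum_\alpha\rho_\alpha|\nabla^Lf_\alpha|\le\sum_\alpha f_\alpha\Big(a_\alpha-z'_\alpha|\nabla^Su|-p_\alpha(z_\alpha)-\frac\eta2\Big).
\end{equation}
Define
\[
\tilde f_\alpha:=\rho_\alpha f_\alpha,\qquad
\tilde a_\alpha:=\frac{(a_\alpha-z'_\alpha|\nabla^Su|)_+}{\rho_\alpha},\qquad
\tilde A_\alpha:=\frac{p_\alpha(z_\alpha)}{\rho_\alpha}>0,
\]
with $\tilde a_\alpha:=0$ where $\nabla^Su$ is undefined. These triples satisfy (C1) on $L$, and \eqref{new C3} implies (C3) with $\eta/2$ because $\rho_\alpha\le1$.

It remains to verify (C2). If $z'_\alpha=0$ then $G'_\alpha(s)=0$, so $\tilde a_\alpha=0$ almost everywhere on $L$ by \eqref{density}. Otherwise we use the inequality
\[
(a-w)_+^k\,w\le \frac{k^k}{(k+1)^{k+1}}\,a^{k+1}\qquad(a,w\ge0),
\]
which is an instance of the AM--GM inequality. Together with \eqref{density}, the identity $z'_\alpha=Q'_\alpha(G_\alpha(s))G'_\alpha(s)$ and \eqref{Q}, it yields
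\[
\int_L(a_\alpha-z'_\alpha|\nabla^Su|)_+^k\,d\cH^{k-1}
\le\frac{k^k}{(k+1)^{k+1}}\,\frac{N_\alpha G'_\alpha(s)}{z'_\alpha}
\le\theta'k^k\omega_{k-1}\,\rho_\alpha^{k-1}p_\alpha(z_\alpha).
\]
Dividing by $\rho_\alpha^k$ we obtain $\int_L\tilde a_\alpha^k\,d\cH^{k-1}\le\theta'k^k\omega_{k-1}\tilde A_\alpha$, which is (C2) in dimension $k-1$.
\end{proof}

\section{Volumes of balls}\label{sec balls}

Throughout this section $M$ is a complete Riemannian manifold of dimension $n\ge2$. We will see that a compact set without a certificate carries a measure satisfying a sharp inequality of Nash type. The next lemma shows that such a measure forces large balls.

For a measure of constant density one could integrate the inequality over concentric balls. Here the density is unknown, and so we shrink all balls at once, each at a speed equal to its current mass, while keeping the relation `$x$ lies in the ball of $y$' symmetric.

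\begin{lemma}\label{lem shrink}
Let $\theta,\eta>0$, and let $\mu=\varphi\,d\vol$ be a probability measure supported in a compact set $S\subseteq M$, with $\varphi\in L^{1+1/n}(M)$. Suppose that every smooth $f\ge0$ satisfies
\begin{equation}\label{Nash}
n(\theta\omega_n)^{1/n}\int f^{1+1/n}\varphi^{1/n}\,d\mu\le\Big(\int f\,d\mu\Big)^{1/n}\int\big(|\nabla f|+\eta f\big)\,d\mu.
\end{equation}
Then $\theta\omega_n\le(1+2\eta/n)^n\,V(1)$.
\end{lemma}

\begin{proof}
Put $E:=\int\varphi^{1/n}d\mu\in(0,\infty)$, and fix $0<\sigma<\delta<1/8$. Choose a smooth symmetric function $\tilde d$ on $M\times M$ such that
\[
d\le\tilde d\le d+\delta\quad\text{and}\quad|\nabla_x\tilde d|\le1\qquad\text{on }S\times S.
\]
To obtain it, mollify $d$ in each variable with the same averaging operator \cite{GW}, divide by a constant slightly larger than 1, and add a small constant. Let $H:\R\to[0,1]$ be smooth and non-decreasing, with $H=0$ on $(-\infty,0]$ and $H=1$ on $[\sigma,\infty)$.

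Define $r_t:M\to\R$ for $t\ge0$ by
\[
r_0=\tfrac12,\qquad\partial_tr_t=-m_t,\qquad m_t(x):=\int H\big(r_t(x)+r_t(y)-\tilde d(x,y)\big)\,d\mu(y).
\]
Restricted to $S$, this is an ordinary differential equation in $C(S)$ with globally Lipschitz right-hand side, so it has a solution for all $t$. Given that solution, $r_t(x)$ solves a scalar equation depending smoothly on $x\in M$, and is thus smooth in $x$.

We suppress $t$, and abbreviate the values of $H$ and $H'$ at $r(x)+r(y)-\tilde d(x,y)$ to $H$ and $H'$. Both are symmetric in $x,y$. Put $g:=m^{1/n}$ and $z:=\nabla r(x)-\nabla_x\tilde d(x,y)$. Then
\begin{equation}\label{derivs}
\nabla m(x)=\int H'z\,d\mu(y),\qquad-\partial_tm(x)=\int H'\,\big(m(x)+m(y)\big)\,d\mu(y).
\end{equation}
The functions $r,m,g$ are non-increasing in $t$. On $S$ we have $r\ge-\frac12$, because $m(x)=0$ as soon as $r(x)\le-\frac12$. Moreover, if $m(x)=0$ then $H=H'=0$ for $\mu$-almost every $y$. So in integrals containing the factor $H'$ we may assume that $m(x),m(y)>0$.

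Apply \eqref{Nash} to $f=H$, as a function of $x$ for fixed $y$ and $t$; by symmetry $\int f\,d\mu=m(y)$. Integrating over $y$ and over $t\in[0,T]$, we get
\begin{equation}\label{three terms}
n(\theta\omega_n)^{1/n}\,W\le P+\eta\int_0^T\!\!\int gm\,d\mu\,dt,
\end{equation}
where
\[
W:=\int_0^T\!\!\iint H^{1+1/n}\varphi(x)^{1/n}\,d\mu\,d\mu\,dt,\qquad
P:=\int_0^T\!\!\iint g(y)\,H'\,|z|\,d\mu\,d\mu\,dt.
\]
Since $\int_0^Tm\,dt=r_0-r_T\le1$, the last integral in \eqref{three terms} is at most $\int g_0\,d\mu$.

\medskip
\emph{The perimeter term.} We claim that
\begin{equation}\label{P}
P\le\frac n2\int g_0\,d\mu.
\end{equation}
As $|\nabla_x\tilde d|\le1$, we have $\langle z,\nabla r(x)\rangle\ge|z|^2-|z|$. Hence
\[
g(y)|z|-g(x)\langle z,\nabla r(x)\rangle\le\big(g(x)+g(y)\big)|z|-g(x)|z|^2\le\frac{(g(x)+g(y))^2}{4g(x)}.
\]
Multiply by $H'$, integrate, use \eqref{derivs}, and symmetrise the last expression in $x$ and $y$. This gives
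\begin{equation}\label{split}
P\le\int\!\!\int_0^Tg\,\langle\nabla m,\nabla r\rangle\,dt\,d\mu+\int_0^T\!\!\iint H'\,\frac{(g(x)+g(y))^3}{8g(x)g(y)}\,d\mu\,d\mu\,dt.
\end{equation}

For fixed $x$ let $q(t):=\frac12|\nabla r_t(x)|^2$, so that $\langle\nabla m,\nabla r\rangle=-q'$ and $q(0)=0$. Since $g$ is continuous, non-negative and non-increasing in $t$,
\[
\int_0^Tg\,q'\,dt=g_T\,q(T)-\int_0^Tq\,dg\ge0.
\]
Thus the first term on the right of \eqref{split} is non-positive.

For the second term we use the inequality
\begin{equation}\label{pair}
\frac{(a+b)^3}{2ab}\le\big(a^{1-n}+b^{1-n}\big)\big(a^n+b^n\big)\qquad(a,b>0).
\end{equation}
By homogeneity it suffices to check it for $a=e^s$ and $b=e^{-s}$. It then reads $\cosh^3s\le\cosh((n-1)s)\cosh(ns)$, which holds for $n\ge2$ since $\cosh2s\ge\cosh^2s$. By \eqref{pair}, symmetry and \eqref{derivs}, the second term is at most
\[
\frac12\int_0^T\!\!\iint H'\,g(x)^{1-n}\big(m(x)+m(y)\big)\,d\mu\,d\mu\,dt
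=\frac12\int\!\!\int_{\{t\le T:\,m>0\}}m^{\frac1n-1}(-\partial_tm)\,dt\,d\mu.
\]
The inner integral on the right equals $n(g_0-g_T)$, and \eqref{P} follows.

\medskip
\emph{The volume term.} Let $\Delta(x):=\int(H-H^{1+1/n})\,d\mu(y)$, so that $0\le\Delta\le m$. For fixed $x,y$, the argument of $H$ decreases at speed at least $m(x)$, while $H-H^{1+1/n}$ is at most 1 and vanishes outside $[0,\sigma]$. Therefore $\int_0^T\Delta^2\,dt\le\int_0^T\Delta m\,dt\le\sigma$, and $\int_0^T\Delta\,dt\le\sqrt{\sigma T}$. It follows that
\[
W\ge\int\big(\tfrac12-r_T\big)\varphi^{1/n}\,d\mu-E\sqrt{\sigma T}.
\]

Partition $S$ into Borel sets $S_1,\dots,S_N$ of diameter at most $\delta$, and let $U_i:=S_i\cap\{r_T>2\delta\}$. For $x,y\in U_i$ we have $H=1$ at all times $t\le T$. So $m\ge\mu(U_i)$ on $U_i$ at all these times, which forces $T\mu(U_i)\le\frac12$. Thus $\mu\{r_T>2\delta\}\le N/2T$. We can therefore choose $T$, independently of $\sigma$, so that the integral of $\varphi^{1/n}\,d\mu$ over $\{r_T>2\delta\}$ is at most $\delta$. As $r_T\le\frac12$, we obtain
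\begin{equation}\label{W}
W\ge(\tfrac12-2\delta)(E-\delta)-E\sqrt{\sigma T}.
\end{equation}

\medskip
\emph{The initial mass.} We have $m_0(x)\le\mu(B_x(1))$ on $S$. By Young's inequality and the symmetry of $d$,
\[
\int\varphi^{1/n}m_0\,d\vol\le\iint_{d(x,y)<1}\frac{\varphi(x)^{1+1/n}+n\,\varphi(y)^{1+1/n}}{n+1}\,d\vol\,d\vol\le V(1)E.
\]
H\"older's inequality now gives
\begin{equation}\label{g0}
\int g_0\,d\mu=\int\big(\varphi^{1+1/n}\big)^{1-1/n}\big(\varphi^{1/n}m_0\big)^{1/n}\,d\vol\le V(1)^{1/n}E.
\end{equation}

Insert \eqref{P}, \eqref{W} and \eqref{g0} into \eqref{three terms}, and let first $\sigma\to0$ and then $\delta\to0$. We arrive at $\frac n2(\theta\omega_n)^{1/n}E\le(\frac n2+\eta)V(1)^{1/n}E$, as required.
\end{proof}

\begin{lemma}\label{lem cert}
If $\theta,\eta>0$ and $(1+2\eta/n)^n\,V(1)<\theta\omega_n$, then every compact $S\subseteq M$, regarded as an $n$-set, carries a $(\theta,\eta)$-certificate.
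\end{lemma}

\begin{proof}
Assume $S\neq\emptyset$, and put $N:=\theta(n+1)^{n+1}\omega_n$. Consider all triples $(f,a,A)$ in which $f\ge0$ is smooth and compactly supported, $a\ge0$ is continuous on $S$, $A>0$, and $\int_Sa^{n+1}d\vol\le NA$. The finite sums of the functions
\[
f\,(a-A-\eta)-|\nabla f|
\]
form a convex cone in $C(S)$. If some member of this cone is strictly positive, then its triples form a certificate.

Otherwise the Hahn--Banach theorem separates the cone from the open cone of strictly positive functions. This gives a probability measure $\mu$ on $S$ against which each of the above functions has non-positive integral. Writing $m:=\int f\,d\mu$ and letting $A$ decrease to $N^{-1}\int_S a^{n+1}d\vol$, we get
\begin{equation}\label{dual}
\int fa\,d\mu-\frac mN\int_Sa^{n+1}\,d\vol\le\int\big(|\nabla f|+\eta f\big)\,d\mu.
\end{equation}
Taking $f=1$ near $S$ shows that $a\mapsto\int a\,d\mu$ is bounded in the norm of $L^{n+1}(S)$. Hence $\mu=\varphi\,d\vol$ with $\varphi\in L^{1+1/n}$, and by density \eqref{dual} holds for all non-negative $a\in L^{n+1}(S)$.

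For $m>0$ substitute $a=(n+1)(\theta\omega_nf\varphi/m)^{1/n}$. The left-hand side of \eqref{dual} becomes $n(\theta\omega_n/m)^{1/n}\int(f\varphi)^{1+1/n}d\vol$, so we obtain \eqref{Nash}. That inequality is trivial for $m=0$, and depends only on the values of $f$ near $S$. Lemma~\ref{lem shrink} now contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
After rescaling we may assume $R=1$. Put $\gamma:=(1-\theta)/(n+2)$, and for $0\le k\le n$ let
\[
\theta_k:=1-(k+1)\gamma,\qquad\eta_k:=2^{k-n}\gamma/4.
\]
Then $(1+2\eta_n/n)^n\theta\le e^{\gamma/2}\theta<\theta+\gamma=\theta_n$. By Lemma~\ref{lem cert}, every compact subset of $M$ carries a $(\theta_n,\eta_n)$-certificate.

Let $D$ be the largest of the distances $\pi/\eps^2$ that Lemma~\ref{lem descent} requires for the parameters $(\theta_k,\theta_{k-1},\eta_k)$, $1\le k\le n$. Since $1-\theta_k/\theta_{k-1}\ge\gamma$, we have $D\le C_n(1-\theta)^{-2}$ for a suitable $C_n$, and we may increase $D$ to this value.

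We show by induction on $k$ that if a $k$-set $S$ carries a $(\theta_k,\eta_k)$-certificate, then $\Ind_DK\le k-1$ for every compact $K\subseteq S$. For $k=0$ this is \eqref{empty}. For $k\ge1$, let $X,Y\subseteq K$ be compact sets at distance at least $D$. By Lemma~\ref{lem descent} they are separated in $S$ by a $(k-1)$-set $L$ carrying a $(\theta_{k-1},\eta_{k-1})$-certificate. Then $L\cap K$ separates them in $K$, and $\Ind_D(L\cap K)\le k-2$ by the induction hypothesis. The case $k=n$ is the theorem.
\end{proof}

\section{Quasi-trees and Urysohn width}

To prove Theorem~\ref{thm tree} we combine Theorem~\ref{thm main} with a linking argument of the kind used in \cite{GL,ABG}: a missing bottleneck gives a long loop, and two successive separators give a small loop linking it from far away.

\begin{proof}[Proof of Theorem~\ref{thm tree}]
By Theorem~\ref{thm main} there is $D$ such that $\Ind_DK\le2$ for all compact $K\subseteq M$. Let $\beta$ witness the uniform 1-acyclicity, and put $\delta:=4(D+\beta(D+1)+1)$. If $M$ is not quasi-isometric to a tree, then Theorem~\ref{thm Manning} provides points $x,y$, a shortest $x$--$y$ path $\Gamma$ with midpoint $m$, and an $x$--$y$ path $P$ avoiding $B_m(\delta)$. Let $\gamma$ be the loop formed by $\Gamma$ and $P$, and define $G:M\to\R^2$ by
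\[
G(p):=\big(d(x,p)-d(x,m),\ d(m,p)-\delta/2\big).
\]
Along $\Gamma$, parametrised by signed arc length $s$ from $m$, we have $G=(s,|s|-\delta/2)$. Along $P$ we have $G_2\ge\delta/2$. Therefore $\|G\|_\infty\ge\delta/4$ on $\gamma$, and $G\circ\gamma$ winds exactly once around the origin.

Choose a 2-chain $c$ over $\Z_2$ with boundary $\gamma$, and a compact set $K$ whose interior contains $c$ and the closure of $B_m(\delta)$. Apply Lemma~\ref{lem zero} with
\[
X_i:=K\cap\{G_i\le-D\},\qquad Y_i:=K\cap\{G_i\ge D\}\qquad(i=1,2)
\]
to obtain $F:K\to\R^2$ with $\Ind_DF^{-1}(0)\le0$. Two points of $F^{-1}(0)$ at distance at least $D$ are separated in $F^{-1}(0)$ by the empty set, so each component of $F^{-1}(0)$ has diameter less than $D$. Also $\|G\|_\infty<D$ on $F^{-1}(0)$. Hence this set lies in $B_m(\delta)$ and, each $G_i$ being 1-Lipschitz, its distance from $\gamma$ is at least $\beta(D+1)+1$. At every point of $\gamma$ there is an $i$ for which $F_i$ and $G_i$ are non-zero and have the same sign. So $F\circ\gamma$ also winds once around the origin.

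Approximate $F$ uniformly by a smooth map $\tilde F$ having 0 as a regular value. If the approximation is close enough, then $\tilde F\circ\gamma$ winds once around the origin, and $\tilde F^{-1}(0)$ is a finite union of disjoint circles $C_j$ in the interior of $K$, each at distance more than $\beta(D+1)$ from $\gamma$. Moreover each $C_j$ has diameter at most $D$. Otherwise, along better and better approximations, a Hausdorff limit of such circles would be a connected subset of $F^{-1}(0)$ of diameter at least $D$.

The mod 2 intersection number of $c$ with $\tilde F^{-1}(0)$ is the parity of the winding number of $\tilde F\circ\gamma$, so $\sum_jc\cdot C_j=1$. On the other hand, each $C_j$ bounds a chain $c_j$ within distance $\beta(D+1)$ of one of its points. This chain misses $\gamma$, whence $c\cdot C_j=\gamma\cdot c_j=0$ for all $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm width}]
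By Theorem~\ref{thm main} there is $D$ such that $\Ind_DK\le n-1$ for all compact $K\subseteq M$. Identify the standard regular $n$-simplex with a subset of $\R^n$ centred at the origin, and fix $c>0$ such that its interior contains $[-2c,2c]^n$. Let $G:M\to N$ be a $(c/D)$-Lipschitz map to a locally finite complex of dimension at most $n$, with uniformly bounded preimages of simplices. We will push $G$ off the interior of every $n$-simplex $\sigma\subseteq N$.

The set $K:=G^{-1}(\sigma)$ is compact, and on it we regard $G$ as a map to $\R^n$. The subsets $\{G_i\le-c\}$ and $\{G_i\ge c\}$ of $K$ are at distance at least $D$. So Lemma~\ref{lem zero} gives a map $F:K\to\R^n$ with no zeros, such that $F_i$ has the sign of $G_i$ wherever $|G_i|\ge c$. Let $\psi:\sigma\to[0,1]$ be continuous, equal to 0 on $[-c,c]^n$ and to 1 outside $[-2c,2c]^n$. The map
\[
(1-\psi\circ G)\,F+(\psi\circ G)\,G
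\]
has no zeros on $K$, because $|G_i|>c$ for some $i$ wherever $\psi\circ G>0$. Its radial projection to $\partial\sigma$ agrees with $G$ on $G^{-1}(\partial\sigma)$.

Doing this in all $n$-simplices, we obtain a continuous map $G'$ from $M$ to the $(n-1)$-skeleton of $N$ such that $G(p)$ and $G'(p)$ lie in a common simplex for every $p\in M$. A fibre of $G'$ is thus contained in the $G$-preimage of a set of diameter at most twice that of a simplex. For the maps to nerves constructed in \cite{BD}, such preimages are uniformly bounded as well, being covered by the members of the underlying cover that meet one given member. Hence $M$ has finite Urysohn $(n-1)$-width.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor contr}]
Suppose $V(R)<\omega_nR^n$ for some $R$. If $n=3$, then $M$ is quasi-isometric to a tree by Theorem~\ref{thm tree}, and so $\asdim M\le1$. In either case Theorem~\ref{thm width} shows that $M$ has finite Urysohn $(n-1)$-width, which is impossible for a uniformly contractible $n$-manifold.
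\end{proof}

\section{Questions}\label{sec questions}

In classical dimension theory one passes from inductive to covering dimension by means of the sum theorem. At a fixed scale we have no such theorem: Lemma~\ref{lem descent} handles one separator at a time, and gives no certificate on a union of separators. This is the only reason for the assumption on the asymptotic dimension in Theorem~\ref{thm width}. For uniformly contractible manifolds, Theorem~\ref{thm main} reduces Gromov's conjecture to the following question, which no longer involves volume.

\begin{problem}
Let $M$ be a complete, uniformly contractible $n$-manifold, and let $D>0$. Must $M$ have a compact subset $K$ for which $\Ind_DK\le n-1$ fails?
\end{problem}

The proofs in the previous section give a positive answer when $n=3$ or $\asdim M\le n$.

\medskip
The scale $(1-\theta)^{-2}R$ in Theorem~\ref{thm main} is probably not optimal. Round spheres suggest the right order, since a sphere of radius $\rho\gg R$ has $1-\theta$ of order $(R/\rho)^2$.

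\begin{problem}
Does Theorem~\ref{thm main} hold with $D=C_n(1-\theta)^{-1/2}R$?
\end{problem}

Finally we return to the three-dimensional question of \cite{BG}, which asks whether a triangulation $X$ of $\R^3$ with uniform subcubic growth is quasi-isometric to a contractible 2-complex. As stated, it has a positive answer whatever the growth. Take a maximal family of disjoint rays in the dual graph of $X$. The rest of that graph has finite components, so the rays extend to a spanning forest of one-ended trees. Delete from $X$ all open tetrahedra and the open triangles dual to the edges of this forest. The remaining 2-complex $Y$ has the same 1-skeleton as $X$. Orient each tree towards its end. Every tetrahedron then has finitely many descendants, and once these are restored, it can be restored together with its outgoing triangle by an elementary expansion. So $Y$ is homotopy equivalent to $X$, hence contractible.

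The growth does matter once contractibility is required to be uniform. Call $X$ \emph{coarsely contractible} if it is quasi-isometric to a uniformly contractible complex.

\begin{problem}
Is every coarsely contractible triangulation of $\R^3$ with uniform subcubic growth quasi-isometric to a uniformly contractible 2-complex?
\end{problem}

\end{document}
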